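# Multicommodity Flow in Matrix Multiplication Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give $(1-\varepsilon)$-approximation schemes for maximum, weighted, concurrent and minimum-cost concurrent multicommodity flow in directed graphs. They run in time $n^{\omega+o(1)}\varepsilon^{-6}$ for any number of commodities, where $\omega<2.372$ is the matrix multiplication exponent. The first three are deterministic. The best previous bound independent of the number of commodities was Mądry's $\tilde O(mn\varepsilon^{-2})$ from 2010, which is cubic on dense graphs. Mądry asked whether this $mn$ "flow-decomposition barrier" can be broken. We break it whenever $m\ge n^{\omega-1+\Omega(1)}$. For maximum multicommodity flow, the exponent $\omega$ is optimal unless triangles can be detected polynomially faster than matrices can be multiplied.

## 1. Introduction

We are given a simple directed graph $G=(V,E)$ with $n$ vertices, $m$ arcs and capacities $u$, together with $k\le n^2$ source–sink pairs $(s_i,t_i)$. We seek flows $f_i$ from $s_i$ to $t_i$ that jointly respect the capacities. Following [Mąd10], we consider four problems.

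- *Maximum multicommodity flow:* maximize $\sum_i|f_i|$.
- *Weighted multicommodity flow:* maximize a positively weighted sum of the $|f_i|$.
- *Concurrent flow:* given demands $d_i$, maximize $\min_i |f_i|/d_i$.
- *Minimum-cost concurrent flow:* the same, with arc costs $c\ge0$ and a budget $\beta$ on the total cost.

All input numbers are polynomially bounded integers.

### Previous results

Work of Garg and Könemann [GK98], Fleischer [Fle00] and Karakostas [Kar08] led to time $\tilde O(m^2\varepsilon^{-2})$. Mądry [Mąd10] gave randomized schemes with time $\tilde O(mn\varepsilon^{-2})$ for the first two problems and $\tilde O((m+k)n\varepsilon^{-2})$ for the last two. He asked whether maximum multicommodity flow can be approximated below the $mn$ barrier, as single-commodity flow can.

Later approximation schemes are faster when there are few commodities. Sherman [She17] obtained $\tilde O(mk\varepsilon^{-1})$ for undirected concurrent flow. Chen, Graur and Sidford [CGS25] obtained $m^{1+o(1)}k\varepsilon^{-1}$ for directed graphs. Kolmogorov [Kol26] gives a further algorithm of this type and a recent survey. For many commodities, Haeupler et al. [HHL+24] obtained time $(m+k)^{1+\delta}$ for any fixed $\delta>0$, but only for constant-factor approximation in undirected graphs.

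On dense graphs with $\Omega(n)$ distinct sources and sinks, each of the $(1-\varepsilon)$-approximation bounds above is $\Omega(n^3)$.

### New result

**Theorem 1.** *For $1/n\le\varepsilon<1$, each of the four problems can be $(1-\varepsilon)$-approximated in time $n^{\omega+o(1)}\varepsilon^{-6}$. For the first three problems the algorithm is deterministic and also returns a $(1+\varepsilon)$-approximate dual length function. For the fourth it succeeds with high probability.*

A list of the arc flows of all commodities can have size $\Omega(kn)$ [Mąd10], so the flow is represented implicitly. The algorithm outputs:

- every value $|f_i|$ and the total flow on every arc, to any inverse-polynomial relative precision;
- a data structure that, given $i$, samples a route of commodity $i$ with probability proportional to its flow, in expected time $n^{1+o(1)}\varepsilon^{-3}$.

For fixed $\varepsilon$, the running time is $O(n^{2.372})$ by [ADV+25]. It is $n^{2.25+o(1)}$ under the bound $\omega\le 9/4$ announced in [OAI26]. It improves polynomially on the earlier bounds whenever $m\min(k,n)\ge n^{\omega+\Omega(1)}$. It does not improve them for very sparse graphs, and its dependence on $\varepsilon$ is worse. Section 6 gives the matching conditional lower bound.

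### Approach and credits

Matrix multiplication can handle all paths at once. However, methods that increase all path variables simultaneously [Coh95, You01, AKR07, HHS23] need a number of rounds that grows with the number of arcs on a path, which can be $n$. We accept about $n$ rounds and make almost all of them cheap.

**Layout (Section 4).** We place the vertices on a line so that, in some near-optimal flow, every route travels a total distance $\tilde O(n/\varepsilon)$ along the line. Orders of this kind, and rerouting through shortcuts, come from work on single-commodity flow [BBST24, BBL+25]; see [HJS26] for a related treatment of costs. Our construction uses the cut-matching game [KRV09, Lou10], ball growing [LR99], and an exchange argument in the style of [RST14].

**Routing (Section 3).** This is the main new algorithm. A route that travels less than $B^j$ splits into $O(B)$ arcs and pieces that travel less than $B^{j-1}$. We route at scale $B^j$ in $O(B\log n)$ rounds, each of which makes one call to the next scale. The matrices at scale $B^j$ have bandwidth about $B^j$. The shrinking bandwidth therefore pays for the growing number of rounds. The result is a flow with near-optimal length and small congestion.

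**Boosting (Section 5).** Multiplicative weights remove the congestion, as in [PST95, HHL+24].

## 2. Setup

We solve one problem that contains all four. Commodity $i$ has ends $s_i\ne t_i$ and a positive integer demand $d_i$. The commodities are partitioned into *groups*. A flow assigns nonnegative amounts to $s_i$–$t_i$ walks. Its load $f(e)$ counts uses of $e$ with multiplicity, and we write $\ell\cdot f=\sum_e\ell(e)f(e)$.

A flow is *serving* if $\sum_{i\in g}|f_i|/d_i=1$ for every group $g$. Its *congestion* is
$$\max\Big\{\max_e \frac{f(e)}{u(e)},\ \frac{c\cdot f}{\beta}\Big\}.$$
Let $\kappa^*$ be the least congestion of a serving flow. Dividing a flow by its congestion makes it feasible.

Singleton groups give the two concurrent problems. For weights $b_i$, use one group and $d_i=\lceil \max_j b_j/(\varepsilon b_i)\rceil$. Then $1/d_i$ is proportional to $b_i$ up to a factor $1+\varepsilon$. When there are no costs, put $c=0$ and $\beta=1$.

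We discard unreachable pairs using transitive closure. If a group becomes empty, the original problem has optimum zero. Otherwise $n^{-O(1)}\le\kappa^*\le n^{O(1)}$. It suffices to achieve error $O(\varepsilon)$, and we assume that $1/\varepsilon\ge 12$ is an integer.

For lengths $y\ge0$, define
$$\alpha(y)=\sum_g\min_{i\in g}d_i\operatorname{dist}_y(s_i,t_i).$$
When $c=0$, the dual problem is to maximize $\alpha(y)/(u\cdot y)$. This ratio is always at most $\kappa^*$.

A *layout* of a multigraph $G^+$ on $V$ consists of a bijection $\tau:V\to\{1,\dots,n\}$ and arc *widths* $w(e)\in\{1,2,\dots\}\cup\{\infty\}$ satisfying
$$w(e)\ge|\tau(\operatorname{head}e)-\tau(\operatorname{tail}e)|.$$
Given a family of layouts and a bound $W$, a walk is *narrow* if its total width is less than $W$ in at least one layout. Define $\alpha^+$ like $\alpha$, but with distances taken over narrow walks of $G^+$.

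Theorem 1 follows from the next two theorems.

**Theorem 2 (layout).** *In time $n^{\omega+o(1)}$ one can compute a set $H$ of shortcut arcs, with capacities and integer costs, and $\operatorname{polylog}n$ layouts of $G^+=G+H$. There are $\operatorname{polylog}n$ shortcuts per vertex pair. For a bound $W=\tilde O(n/\varepsilon)$, the following hold.*

*(a) Each $a\in H$ has a distribution over walks in $G$ with the same ends and cost at most $c(a)$. Sending $u(a)$ units by this distribution, for all $a$ at once, puts load at most $\varepsilon u(e)$ on each $e\in E$.*

*(b) With high probability, $G^+$ has a serving flow on narrow walks with congestion at most $(1+\varepsilon)\kappa^*$.*

*(c) If $c=0$, the construction is deterministic, shortcuts have cost zero, and (b) always holds. Moreover, lengths $y^+\ge0$ on $G^+$ can be converted in time $\tilde O(n^2)$ to lengths $y$ on $G$ with $u\cdot y\le u\cdot y^+$ and $\alpha(y)\ge\alpha^+(y^+)$.*

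*(d) Loads on $H$ can be converted to the resulting loads on $E$ in time $n^{\omega+o(1)}$. A walk for $a\in H$ can be sampled in expected time $\tilde O(w(a))$, where $w(a)$ is its least width.*

**Theorem 3 (routing).** *Let $G^+$ have $\operatorname{polylog}n$ arcs per vertex pair and $\operatorname{polylog}n$ layouts, and let $n\le W\le n^{O(1)}$. Suppose we are given positive integer lengths $\ell$ and a number $\Lambda$ with $k/\varepsilon\le\Lambda\le n^{O(1)}$. A deterministic algorithm with running time $Wn^{\omega-1+o(1)}\varepsilon^{-2}$ returns one of the following:*

1. *a serving flow $f$, with its loads, such that $\ell\cdot f\le(1+4\varepsilon)\Lambda$ and $f\le n^{o(1)}\varepsilon^{-1}u$;*
2. *a vector $y\ge0$ such that $\alpha^+(\ell+y)>\Lambda+u\cdot y$.*

The flow in outcome 1 need not use narrow walks. Capacities and lengths on $G^+$ have polylogarithmically many bits. Loads are always computed as upper estimates with inverse-polynomial relative error.

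## 3. Routing: proof of Theorem 3

Set
$$B=2^{\lceil\sqrt{\log_2 n}\rceil},\qquad D=\lceil\log_BW\rceil,\qquad h=2B.$$
Then $D=O(\sqrt{\log n})$, so both $B$ and $(\log n)^{O(D)}$ are $n^{o(1)}$. Choose a power of two $\delta=\Theta(\varepsilon/(hD))$ with
$$(1+\delta)^{(h+1)D+2}\le1+\varepsilon. \tag{1}$$
Let $r_{\max}$ be the power of two in $[2\Lambda,4\Lambda)$, and put
$$\nu=2\log_2r_{\max}+1,\qquad \rho=4\cdot3^{D+1}\nu/\varepsilon=n^{o(1)}/\varepsilon.$$

The *grid* consists of the numbers $2^a(1+b\delta)$ with integers $a\ge0$ and $0\le b<1/\delta$. For $x\ge1$, write $\lceil x\rceil_\delta$ and $\lfloor x\rfloor_\delta$ for rounding to the grid. Each changes $x$ by a factor of at most $1+\delta$. Let $\Gamma$ be the set of grid points up to $r_{\max}$. Then $|\Gamma|=n^{o(1)}/\varepsilon$.

### 3.1 Copies, items and rules

Each arc $e$ has *copies* of lengths $2^a\lceil\ell(e)\rceil_\delta$ for $a=0,1,\dots$. Only the $O(\log n)$ copies of length at most $r_{\max}$ are ever used. Every copy has a counter, which starts at zero and never decreases. The copy is *live* while its counter is at most $\rho u(e)$.

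For $1\le j\le D$, a *level-$j$ item* is a tuple $(\pi,j,s,t,r)$. Here $\pi$ is a layout, $|\tau_\pi(s)-\tau_\pi(t)|<B^j$, and $r\in\Gamma$. The item goes from $s$ to $t$ and has *length* $r$.

A *step* for this item is either a copy of an arc with $w_\pi(e)<B^j$, or a level-$(j-1)$ item of layout $\pi$. There are no level-0 items.

A *rule* for the item is a sequence of between $1$ and $h$ consecutive steps from $s$ to $t$ whose rounded total length is at most $r$. The rounded total starts at $0$ and is accumulated from left to right by
$$\sigma\oplus r'=\lceil\sigma+r'\rceil_\delta.$$
The steps of a rule are its *children*.

A *level-$(D+1)$ item* is a pair $(g,r)$, where $g$ is a group and the length $r\le r_{\max}$ is a positive integer. It has one rule for each layout $\pi$ and each $i\in g$ with $d_i\le r$. This rule has the single child $(\pi,D,s_i,t_i,\lfloor r/d_i\rfloor_\delta)$, with multiplicity $d_i$.

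At every level, the lengths of a rule's children, counted with multiplicity, sum to at most the length of its item.

Let $Z$ be a power of two that bounds both the number of rules of any item and the number of sequences of at most $h$ steps. We can take $\log Z=O(B\log n)$.

### 3.2 The recursive procedure

The input $x\ge0$ assigns a requested amount to each level-$j$ item.

> **Route$(j,x)$.** Let $A$ be the set of all possible children at level $j$. Set $\operatorname{got}(q)=0$ for every level-$j$ item $q$. For $t=0,1,\dots,\log_2Z$:
>
> 1. For each $q$ with $\operatorname{got}(q)<x(q)$, *attempt* every rule of $q$ whose children all lie in $A$, with amount $2^tx(q)/Z$.
> 2. For each child $q'$, let $x'(q')$ be the total amount of this round's attempts containing $q'$, counted with multiplicity.
> 3. For each copy $q'$ with $x'(q')>0$, add $x'(q')$ to its counter. This request succeeds if the copy is still live, and fails otherwise. If $j>1$, serve all requests for items by one call to Route$(j-1,x')$.
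> 4. Remove the failed children from $A$. An attempt succeeds if none of its children failed. Add the amounts of the successful attempts of $q$ to $\operatorname{got}(q)$.
>
> At the end, a requested item $q$ succeeds if $\operatorname{got}(q)\ge x(q)$, and fails otherwise.

The counters are global, while $A$ is local to the call. The *weight* of a request is its amount times the length of the requested item or copy.

**Lemma 4.** *The total weight requested from copies during Route$(j,x)$, including its recursive calls, is at most $3^j$ times the weight of $x$.*

*Proof.* Fix an item $q$. Its attempts in round $0$ total at most $x(q)$. A rule attempted in round $t+1$ succeeded in round $t$ with half the amount. The successful amount before the last round in which $q$ makes attempts is less than $x(q)$. So all attempts of $q$ total at most $3x(q)$.

Hence the requests to children, over all rounds, have at most three times the weight of $x$. Induct on $j$. ∎

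**Lemma 5.** *In a call at level $j\le D$, each successful item $q=(\pi,j,s,t,r)$ has a distribution over $s$–$t$ walks of copies, each of length at most $r$. Send $x(q)$ units by this distribution for every successful $q$. Then each copy carries at most the amount successfully requested from it during the call.*

*At level $D+1$ the same load bound holds. There, one unit of $(g,r)$ is a flow $f$ with $\sum_{i\in g}|f_i|/d_i=1$ and $\ell\cdot f\le r$.*

*Proof.* Choose a successful attempt of $q$ with probability equal to its amount divided by $\operatorname{got}(q)$. Replace each child item by a walk drawn from its distribution in that round's recursive call, and concatenate. At level $D+1$, send $d_i$ units along the child's walk.

Since $x(q)\le\operatorname{got}(q)$, each attempt carries at most its amount. Thus each successful child request carries at most its amount, and failed requests carry nothing. Induct on $j$. ∎

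Let $\ell'(e)$ be the length of the shortest copy of $e$ that is live after all calls have ended. Requests to this copy never failed.

**Lemma 6.** *Suppose a nonempty $s$–$t$ walk $P$ satisfies $w_\pi(P)<B^j$ and $(1+\delta)^{(h+1)j}\ell'(P)\le r$. Then the item $(\pi,j,s,t,r)$ never fails.*

*Proof.* We induct on $j$. Split $P$ by repeatedly removing the longest prefix of width less than $B^{j-1}$, followed by one arc if any remains. A prefix and its following arc have total width at least $B^{j-1}$. So there are at most $B-1$ single arcs and at most $B$ prefixes. For $j=1$, all the prefixes are empty.

Represent each single arc $e$ by its copy of length $\ell'(e)$. Represent each nonempty prefix $P'$ by the level-$(j-1)$ item with the same ends and length
$$\big\lceil(1+\delta)^{(h+1)(j-1)}\ell'(P')\big\rceil_\delta.$$
None of these steps ever fails. There are at most $h$ of them, so their rounded total is at most
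$$(1+\delta)^{h}\,(1+\delta)^{(h+1)(j-1)+1}\,\ell'(P)\le r.$$
They therefore form a rule that succeeds whenever it is attempted. If the item is still unsatisfied in round $\log_2Z$, this rule alone supplies the full requested amount. ∎

Apply the lemma to the children of a top-level item. If $(g,r)$ ever fails, then
$$(1+\delta)^{(h+1)D+1}\,d_i\,\ell'(P)>r \tag{2}$$
for every $i\in g$ and every narrow $s_i$–$t_i$ walk $P$.

### 3.3 Producing a flow or a certificate

All groups search for a length in parallel. Each phase is one call to Route$(D+1,\cdot)$, in which every unfinished group requests one unit of one item $(g,r)$.

A group tries $r=1,2,4,\dots,r_{\max}$ until its first success. It then bisects between a failed value and a successful value, treating $0$ as failed. It stops with a successful value $r_g$ such that $r_g-1$ failed. If it never succeeds, put $r_g=r_{\max}+1$.

There are at most $\nu$ phases, and every length tried by $g$ is at most $2r_g$. Let $R=\sum_g r_g$.

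**Case $R\le(1+4\varepsilon)\Lambda$.** Every group succeeded, because $R<r_{\max}$. Add up the flows that Lemma 5 gives for the items $(g,r_g)$. The sum $f$ is serving and has $\ell\cdot f\le R$. Successful requests to any one copy of $e$ total at most $\rho u(e)$. Hence $f\le O(\rho\log n)\,u$. This is outcome 1.

**Case $R>(1+4\varepsilon)\Lambda$.** Put $y(e)=0$ if the first copy of $e$ is live, and $y(e)=\ell'(e)$ otherwise. Then $\ell'\le(1+\delta)(\ell+y)$.

If $y(e)>0$, the copy of length $y(e)/2$ has a counter above $\rho u(e)$. The top-level requests have total weight at most $2\nu R$. Lemma 4 therefore gives
$$\tfrac12\rho\,(u\cdot y)\le3^{D+1}\cdot2\nu R,$$
that is, $u\cdot y\le\varepsilon R$.

By (1) and (2),
$$(1+\varepsilon)\,\alpha^+(\ell+y)\ge\sum_g(r_g-1)\ge R-k\ge(1-\varepsilon)R.$$
Consequently
$$\alpha^+(\ell+y)-u\cdot y\ge(1-3\varepsilon)R>(1-3\varepsilon)(1+4\varepsilon)\Lambda\ge\Lambda.$$
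This is outcome 2.

### 3.4 Implementation by banded matrix products

Level $D+1$ is handled explicitly, in time $kn^{o(1)}$ per round. At a level $j\le D$, a round needs two operations for a given set $A$:

- count, for each item, its rules with all children in $A$;
- given an amount $z(q)$ on every such rule of each item $q$, find the total amount on each child.

Fix a layout and order rows and columns by it. Let $A_r[v,v']$ be the number of steps in $A$ from $v$ to $v'$ of length $r$. Below, terms whose rounded length exceeds $r_{\max}$ are omitted.

Start with $F_{0,0}=I$ and $F_{0,\sigma}=0$ for $\sigma>0$, and compute
$$F_{i+1,\sigma'}=\sum_{\sigma\oplus r=\sigma'}F_{i,\sigma}A_r\qquad(0\le i<h).$$
Then $F_{i,\sigma}[s,v]$ counts the $i$-step sequences from $s$ to $v$ with rounded length $\sigma$. The rule count of $(\pi,j,s,t,r)$ is $\sum_{i\ge1}\sum_{\sigma\le r}F_{i,\sigma}[s,t]$.

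For the second operation, let $C_\sigma[s,t]=\sum_{r\ge\sigma}z(\pi,j,s,t,r)$. Start with $N_{h+1,\sigma}=0$ and compute
$$N_{i,\sigma}=C_\sigma+\sum_rN_{i+1,\sigma\oplus r}A_r^{\mathsf T}\qquad(h\ge i\ge1).$$
The entry $N_{i,\sigma}[s,v]$ is the total amount on rules that begin with a fixed $i$-step sequence from $s$ to $v$ of rounded length $\sigma$. So a step in $A$ from $v$ to $v'$ of length $r$ receives
$$\sum_{i=0}^{h-1}\sum_\sigma\big(F_{i,\sigma}^{\mathsf T}N_{i+1,\sigma\oplus r}\big)[v,v'].$$

**Precision.** All amounts are multiples of $Z^{-(D+1)}$. They are at most $n^{O(1)}$, by the proof of Lemma 4. Counts are at most $Z$. So exact arithmetic needs $O(D\log Z)=n^{o(1)}$ bits.

**Time per call.** A round uses $\tilde O(h|\Gamma|^2)$ products of $n\times n$ matrices of bandwidth $O(hB^j)$. A product of bandwidth $b\le n$ splits into $O(n/b)$ products of $b\times b$ blocks. Since $\omega\ge2$, it costs
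$$n^{1+o(1)}b^{\omega-1}\le b\,n^{\omega-1+o(1)}.$$
The bound on the right also holds for $b>n$. Thus a level-$j$ call, excluding recursion, costs $B^jn^{\omega-1+o(1)}\varepsilon^{-2}$.

**Total time.** The number of level-$j$ calls is at most
$$\nu(\log_2Z+1)^{D+1-j}=B^{D-j}n^{o(1)}.$$
Every level therefore costs $B^Dn^{\omega-1+o(1)}\varepsilon^{-2}$. Since $B^D\le BW$, the claimed running time follows.

**Loads.** Store all calls and traverse them from the top. Suppose the output flow uses $\xi$ units of an item $q$ in some call. Then each successful round-$t$ attempt of $q$ carries
$$\xi\cdot\frac{2^tx(q)}{Z\operatorname{got}(q)}.$$
The second operation, applied with the set $A$ at the end of round $t$, passes these amounts to the children.

Every successful attempt has probability at least $1/(3Z)$. So rounding the amounts upward to $O(D\log Z)$ bits gives any desired inverse-polynomial relative error. The traversal obeys the same time bound as the original computation. This proves Theorem 3. ∎

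## 4. Layouts: proof of Theorem 2

We use the following known algorithms.

- An integral minimum-cost flow on $M$ arcs, with integer data bounded by $n^{O(1)}$, can be found deterministically in time $M^{1+o(1)}\operatorname{polylog}n$ [BCK+23].
- Optimal dual potentials are shortest-path distances in the residual graph. They can be found in randomized time $\tilde O(M)$ [BNW22]. For maximum flow, a graph search gives a minimum cut instead.
- Dynamic trees make a flow acyclic and decompose it implicitly into at most $M$ paths, with their ends and amounts, in time $\tilde O(M)$ [ST83]. Each path follows the current outgoing arc at every vertex. Recording the changes of current arcs lets us list any one path in time near-linear in its number of arcs. Replaying the decomposition with new path amounts gives the new loads in time $\tilde O(M)$.

### 4.1 A deterministic cut player

**Lemma 7.** *Let $p$ be even. Let $x_1,\dots,x_p$ be Euclidean points with mean $\mu$, and let $\Phi=\sum_j\|x_j-\mu\|^2$. From their squared distances one can find, with $\tilde O(p^2)$ operations, a bisection $(I_0,I_1)$ of the indices with the following property. Every doubly stochastic matrix $\bar M$ supported on $(I_0\times I_1)\cup(I_1\times I_0)$ satisfies*
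$$\sum_{i,j}\bar M_{ij}\|x_i-x_j\|^2=\Omega(\Phi/\log^2p).$$

*Proof.* Assume $\Phi>0$ and put $\sigma^2=\Phi/p$. We first find a set $L$ of at least $p/8$ points such that the distances $z_j=\operatorname{dist}(x_j,L)$ satisfy $\sum_jz_j^2=\Omega(\Phi/\log^2p)$.

If the ball of radius $\sigma/2$ about some $x_i$ contains at least $p/4$ points, let $L$ be those points. Then
$$\Phi\le\sum_j\|x_j-x_i\|^2\le2\sum_jz_j^2+\Phi/2,$$
as required.

Otherwise, join two points by an edge when their distance is at most $\sigma/(2\lceil\log_2p\rceil+2)$. In the remaining graph, grow breadth-first balls $V_0\subseteq V_1\subseteq\cdots$ from any point until $|V_{r+1}|\le2|V_r|$. Add $V_r$ to $L$ and delete $V_{r+1}$. Since $r\le\log_2p$, the deleted set has Euclidean radius at most $\sigma/2$. It therefore has fewer than $p/4$ points.

Repeat until at least $p/4$ points have been deleted. Now $|L|\ge p/8$. At least $p/2$ points survive, and none is adjacent to $L$. So $L$ is again as required.

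Bisect the indices at a median $\zeta$ of the $z_j$. Since $z$ vanishes on $L$, we have $\sum_j(z_j-\zeta)^2\ge p\zeta^2/8$. Hence $\sum_jz_j^2\le18\sum_j(z_j-\zeta)^2$. For $i$ and $j$ on opposite sides,
$$\|x_i-x_j\|^2\ge(z_i-z_j)^2\ge(z_i-\zeta)^2+(z_j-\zeta)^2.$$
Sum this with weights $\bar M_{ij}$. ∎

### 4.2 Cut or mix

Fix a sufficiently large integer $T=\Theta(\log^3n)$, and put $\gamma=1/(20T)$.

Let $U\subseteq V$, and let $F$ be a nonempty set of arcs of $G[U]$. Write $\deg(v)$ for the total capacity of the arcs of $F$ with tail $v$. Set
$$\theta=\frac{u(F)}{4|U|},\qquad p_v=2\Big\lfloor\frac{\deg(v)}{2\theta}\Big\rfloor,\qquad p=\sum_vp_v.$$
Then $p\le4|U|$, and
$$\theta p_v\le\deg(v),\qquad \deg(v)\le2\theta p_v\ \text{ if }p_v>0,\qquad \theta p\ge u(F)/2. \tag{3}$$

**Lemma 8.** *Let $\lambda>0$ be a rational with $O(\log n)$ bits. In time $|U|^\omega n^{o(1)}$ one can obtain one of two outcomes.*

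***Cut.*** *A set $S\subset U$, and a partition of the arcs from $S$ to $U\setminus S$ into a set $C$ and a set of "paid" arcs, such that*
$$\min\{\deg(S),\deg(U\setminus S)\}\ge u(C)+\gamma u(F)/16.$$
*Each arc $e$ is paid with probability at most $2c(e)/(\gamma\lambda)$.*

***Mix.*** *A set $X\subseteq\{v:p_v>0\}$ with $\deg(X)\ge u(F)/4$, and a nonnegative $U\times U$ matrix $Y$, such that*
$$\sum_{x\in U}\min\Big\{\frac{Y(v,x)}{p_v},\frac{Y(x,v')}{p_{v'}}\Big\}\ge\frac12\qquad\text{for all }v,v'\in X. \tag{4}$$
*In addition, the demands $\theta Y(v,x)$ are routed simultaneously in $G[U]$, on walks of cost at most $T\lambda$, with load at most $(4T/\gamma)u$.*

*If $c=0$, the algorithm is deterministic.*

*Proof.* Place $p_v$ tokens at each vertex $v$. We maintain $p\times p$ matrices $0\le Y_t\le\bar Y_t$, where $\bar Y_t$ is doubly stochastic. Initially both are the identity.

In round $t=1,\dots,T$, apply Lemma 7 to the columns of $\bar Y_{t-1}$. One matrix product gives their distances. Then solve two flow problems, one from $I_0$ to $I_1$ and one from $I_1$ to $I_0$. In each problem:

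- every token sends or receives at most one unit;
- each arc $e$ of $G[U]$ has capacity $4u(e)/(\gamma\theta)$;
- the objective is to maximize $|f|-c\cdot f/\lambda$.

All capacities are multiples of $1/u(F)$, so these are minimum-cost flow problems with polynomially bounded data.

**Case 1: an optimal flow has $|f|<(1-\gamma)p/2$.** Let $a_v$ and $b_v$ count the source and sink tokens at $v$. Take optimal dual potentials and clip them to $[0,1]$. This gives $\varphi:U\to[0,1]$ with
$$\sum_v\big(a_v\varphi(v)+b_v(1-\varphi(v))\big)+\sum_{e=(v,v')}\frac{4u(e)}{\gamma\theta}\Big(\varphi(v')-\varphi(v)-\frac{c(e)}\lambda\Big)_+<(1-\gamma)\frac p2.$$

For $\xi\in[0,1)$, let $S=\{v:\varphi(v)\le\xi\}$. An arc $e=(v,v')$ leaving $S$ is paid if $\xi<\varphi(v)+c(e)/\lambda$, and belongs to $C$ otherwise. For uniform $\xi$, the left side of the display is the expectation of
$$a(U\setminus S)+b(S)+\frac{4u(C)}{\gamma\theta}.$$

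Call $\xi$ *good* if this quantity is at most $(1-\gamma/2)p/2$. By Markov's inequality, the good values have measure at least $\gamma/2$. Find them by a sweep and choose one uniformly. An arc $e$ is paid only on an interval of length at most $c(e)/\lambda$, which gives the probability bound. If $c=0$, take any good value.

For good $\xi$, both $a(S)$ and $b(U\setminus S)$ are at least $\gamma p/4$, and $u(C)\le\gamma\theta p/8$. By (3), this is the Cut outcome.

**Case 2: both flows have value at least $(1-\gamma)p/2$.** Decompose them into paths. By optimality, each path has cost at most $\lambda$. Let $M_t[i,j]$ be the amount sent from token $i$ to token $j$.

Greedily add mass at most $\gamma p$ to obtain a doubly stochastic matrix $\bar M_t\ge M_t$ supported across the bisection. Set
$$Y_t=Y_{t-1}\frac{I+M_t}2,\qquad \bar Y_t=\bar Y_{t-1}\frac{I+\bar M_t}2.$$

Column $x_j$ of $\bar Y_{t-1}$ becomes $\sum_i\bar M_t[i,j](x_i+x_j)/2$. The mean column remains $(1/p,\dots,1/p)$. By convexity and the parallelogram law, $\Phi$ decreases by at least
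$$\frac14\sum_{i,j}\bar M_t[i,j]\,\|x_i-x_j\|^2=\Omega(\Phi/\log^2p).$$

**Suppose Case 2 occurs in all $T$ rounds.** Initially $\Phi\le p$, so finally $\Phi\le1/(100p^2)$. Every entry of $Y_T\le\bar Y_T$ is then at most $1.1/p$.

The column sums of $Y_{t-1}$ are at most one, so round $t$ loses total mass at most $\gamma p/2$. Thus $Y_T$ has total mass at least $p-p/40$.

Let $Y(v,x)$ be the sum of $Y_T[i,j]$ over tokens $i$ at $v$ and $j$ at $x$. Let $X$ consist of the vertices with $p_v>0$ whose row sum and column sum in $Y$ are both at least $0.9p_v$. Vertices violating the row condition hold at most $p/4$ tokens, and the same is true for columns. Hence $\deg(X)\ge\theta p/2\ge u(F)/4$.

The two vectors in (4) each have mass at least $0.9$. Both are bounded by the vector $(1.1p_x/p)_x$, which has mass $1.1$. Their pointwise minimum therefore has mass at least $0.7$, proving (4).

To route $Y$, expand the product defining $Y_T$ as a sum over token trajectories. Replace a move from $i$ to $j$ in round $t$ by one of that round's flow paths from $i$ to $j$, chosen in proportion to its amount. The resulting walks have cost at most $T\lambda$.

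All factors have row and column sums at most one. So the trajectories making a given move in round $t$ have total weight at most $M_t[i,j]/2$. The two flows of a round thus contribute load at most $4u/(\gamma\theta)$ together. Sum over rounds and multiply by $\theta$.

The algorithm uses $O(T)$ matrix products and flow computations, on numbers with polylogarithmically many bits. ∎

### 4.3 One layout

**Lemma 9.** *Let $\eta\in(0,1)$ and $\Delta>0$ be rationals with $O(\log n)$ bits. In time $n^{\omega+o(1)}$ one can construct shortcuts $H$ and a layout of $G+H$ satisfying Theorem 2(a), with $\eta$ in place of $\varepsilon$, and Theorem 2(d).*

*There are also charges $\operatorname{ch}(e)\ge0$ and coefficients $Q(a,e)\ge0$, for $e\in E$ and $a\in H$, with*
$$\mathbb E[\operatorname{ch}(e)]=\tilde O(n\,c(e)/\Delta),\qquad \sum_eQ(a,e)u(e)\le u(a).$$
*For every outcome of the construction, each simple path $P$ in $G$ has a random rerouting $P'$ in $G+H$, with the same ends, such that:*

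1. *$P'$ uses only shortcuts and arcs of $P$, the latter at most once each. It uses $a\in H$ at most $\sum_{e\in P}Q(a,e)$ times in expectation.*
2. *$c(P')\le c(P)+\Delta$.*
3. *$w(P')\le\tilde O(n/\eta)+2\operatorname{ch}(P)$.*

*Proof.* Let $J=\Theta(\log^2n)$ be sufficiently large, and put $K=\lceil32TJ/(\gamma\eta)\rceil$.

**The order.** We order vertex sets, called *blocks*, recursively, starting from $V$. For a block $U$ with $|U|\ge2$, put
$$\lambda_U=\frac{\Delta|U|}{2TJn}.$$
Maintain an arc set $F$, initially all arcs of $G[U]$, and an initially empty set of *retired* arcs. The invariant is:

> After deleting $F$ and the retired arcs from $G[U]$, every strongly connected component has at most $|U|/2$ vertices.

While $F$ is nonempty, apply Lemma 8 to $G[U]$, $F$ and $\lambda_U$.

- On **Mix**, retire the arcs of $F$ with tail in $X$ and remove them from $F$. We call this arc set a *core* of $U$.
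- On **Cut**, retire the paid arcs. Let $S'$ be the side with at most $|U|/2$ vertices. Remove from $F$ the arcs with tail in $S'$, and then add $C$ to $F$.

Mix leaves the set of deleted arcs unchanged. After Cut, no undeleted arc goes from $S$ to $U\setminus S$, so each component lies within one side. Components in $S'$ are small, and no arc within the other side has been restored. The invariant is preserved.

Mix reduces $u(F)$ by at least a quarter. Cut reduces it by at least a $\gamma/16$ fraction. So $F$ becomes empty after $O(\gamma^{-1}\log n)$ steps, and $U$ has $O(\log n)$ cores.

Now delete the retired arcs and order the strongly connected components topologically. Recurse on the vertex set of each component, using its full induced subgraph of $G$. This defines $\tau$.

The recursion has depth $O(\log n)$, and blocks at the same depth are disjoint. The total time is therefore $n^{\omega+o(1)}$. By the choice of $J$, each vertex lies in the blocks of at most $J$ cores. Hence
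$$\sum_{\text{cores}}|U|\le Jn. \tag{5}$$

**Charges.** Let $\operatorname{ch}(e)$ be the sum of $|U|$ over the blocks in which $e$ is paid. One step in a block $U$ contributes at most
$$\frac{2c(e)|U|}{\gamma\lambda_U}=\tilde O(n\,c(e)/\Delta)$$
in expectation. Only polylogarithmically many steps involve $e$.

**Shortcuts.** Consider a core of $U$ with data $\theta$ and $Y$. For each $v\ne x$ with $Y(v,x)>0$, add a shortcut $a=(v,x)$ with
$$u(a)=8\theta Y(v,x)/K,\qquad c(a)=\lfloor T\lambda_U\rfloor,\qquad w(a)=|U|.$$
The width of an original arc is the distance between its ends in $\tau$.

The distribution of $a$ is the normalized $v$–$x$ routing from Lemma 8. Its walks have integer costs, so they cost at most $c(a)$. The total load is at most $J(8/K)(4T/\gamma)u\le\eta u$. This proves (a).

Put $Q(a,e)=2Y(v,x)/(Kp_{\operatorname{tail}e})$ if $e$ belongs to this core and has tail $v$ or $x$. Otherwise put $Q(a,e)=0$. By (3), $\sum_eQ(a,e)u(e)\le u(a)$.

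**Rerouting.** Start with $P$ and process the cores in any order. If the current walk contains at most $2K$ arcs of a core, do nothing. Otherwise, choose $e$ uniformly among the first $K$ of them and $e'$ uniformly among the last $K$. Let $v$ and $v'$ be their tails.

Choose $x$ with probability proportional to its summand in (4). Replace the portion of the walk from $v$ to $v'$ by the core's shortcuts $(v,x)$ and $(x,v')$, omitting loops.

A given core arc is chosen with probability at most $1/K$. By (4), the vertex $x$ is chosen with probability at most $2Y(v,x)/p_v$, and also at most $2Y(x,v')/p_{v'}$. This proves property 1.

Each core adds cost at most $2T\lambda_U$. By (5), the total added cost is at most $\Delta$. This proves property 2.

The final walk contains at most $2K$ arcs and two shortcuts of each core. Suppose an original arc points backward in $\tau$. It must have been retired in the smallest block $U$ containing both its ends. It is therefore a core arc or a paid arc of $U$, and its width is less than $|U|$.

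By (5), the walk moves backward by at most $2KJn+\operatorname{ch}(P)+2Jn$ in total. Its forward movement exceeds its backward movement by at most $n$. Its shortcuts have total width at most $2Jn$. This proves property 3.

**Loads and sampling.** Given loads on the shortcuts of a core, define a token matrix $N$ as follows. For tokens $i$ at $v$ and $j$ at $x$, let $N[i,j]$ be the load on $(v,x)$ divided by $Y(v,x)$, rounded up with small relative error. Let it be zero if there is no such shortcut.

Let $Y_{>t}$ be the product of the factors $(I+M_{t'})/2$ with $t'>t$. A round-$t$ flow path from token $i$ to token $j$ then carries its original amount times
$$\tfrac12\big(Y_{t-1}^{\mathsf T}N\,Y_{>t}^{\mathsf T}\big)[i,j].$$
Replaying the path decompositions gives the loads on $E$.

To sample a walk for a shortcut, draw its pair of end tokens using stored prefix sums. Draw the trajectory backward using the stored matrices $Y_t$ and $M_t$, and list one flow path for each move. This takes time $\tilde O(|U|)$, proving (d). ∎

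### 4.4 Completing the proof of Theorem 2

For each $\Delta=\varepsilon2^b$ with $0\le b\le O(\log n)$, run Lemma 9 independently $\Theta(\log n)$ times. Let $\eta$ be $\varepsilon$ divided by the total number of runs. Let $H$ be the union of all the shortcuts. In the layout of one run, shortcuts from other runs have width $\infty$. Parts (a) and (d) follow.

For (b), fix a basic optimal solution of the path linear program. It uses $O(n^2)$ simple paths. Assign a path $P$ the scale $b$ with $2^b\le c(P)<2^{b+1}$, or $b=0$ if $c(P)=0$.

By Markov's inequality, each run at this scale has $\operatorname{ch}(P)=\tilde O(n/\varepsilon)$ with probability at least $1/2$. With high probability, every one of the paths has such a run. Reroute each path in such a run, splitting its flow according to the distribution of $P'$.

The new walks are narrow for a suitable $W=\tilde O(n/\varepsilon)$. Loads on $E$ do not increase. The load on a shortcut $a$ is at most $\sum_eQ(a,e)\kappa^*u(e)\le\kappa^*u(a)$. Positive path costs grow by a factor of at most $1+\varepsilon$. Zero costs remain zero, because costs are integers and $\varepsilon<1$. This proves (b).

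If $c=0$, use a single deterministic run with $\Delta=\eta=\varepsilon$. All charges and shortcut costs vanish, so every rerouting of every simple path is narrow. Given $y^+$, define
$$y(e)=y^+(e)+\sum_aQ(a,e)y^+(a).$$
Within one core, the added term depends only on the tail of $e$. So $y$ can be computed in time $\tilde O(n^2)$. Lemma 9 gives $u\cdot y\le u\cdot y^+$, and $y(P)\ge\mathbb E[y^+(P')]$ for every simple path $P$. Hence $\alpha(y)\ge\alpha^+(y^+)$, proving (c). ∎

## 5. Proof of Theorem 1

Apply Theorem 2 once. We test a guess $\kappa$ for the optimal congestion as follows.

**The test.** Multiply all capacities of $G^+$ and the budget by $\kappa$. Maintain a weight for each arc of $G^+$ and one more, indexed by $0$, for the budget. All weights start at one. Let $p$ denote the weights normalized to sum to one.

Choose an integer $S=n^{O(1)}$ with $\varepsilon S\ge u(E\cup H)+\beta+k$. In each iteration, call Theorem 3 with $\Lambda=(1+2\varepsilon)S$ and
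$$\ell(e)=\Big\lceil\frac{Sp_e}{u(e)}\Big\rceil+\Big\lceil\frac{S(p_0+\varepsilon)}\beta\Big\rceil c(e).$$
Every flow of congestion at most one satisfies $\ell\cdot f\le\Lambda$. If $c=0$, we also have $u\cdot\ell\le\Lambda$.

If outcome 2 occurs, *reject* $\kappa$. In this case no serving flow on narrow walks has congestion at most one, since such a flow would give
$$\alpha^+(\ell+y)\le(\ell+y)\cdot f\le\Lambda+u\cdot y.$$
If $c=0$, the vector $y^+=\ell+y$ satisfies, in terms of the unscaled capacities,
$$\alpha^+(y^+)>\kappa\,(u\cdot y^+). \tag{6}$$

If outcome 1 occurs, put $b_e=f(e)/u(e)$ and $b_0=c\cdot f/\beta$, using the computed upper estimates of the loads. The bound on $\ell\cdot f$ gives
$$p\cdot b+\varepsilon b_0\le1+O(\varepsilon).$$
Together with the load bound of Theorem 3, this shows that all entries of $b$ are at most some $\bar\rho=n^{o(1)}/\varepsilon$. Multiply each weight $j$ by $1+\varepsilon b_j/\bar\rho$.

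Suppose there are $M$ weights and $L=\lceil\bar\rho\varepsilon^{-2}\ln M\rceil$ iterations pass without rejection. Let $\bar b$ be the average of the vectors $b$. Comparing weight $j$ with the total weight gives
$$(1+\varepsilon)^{L\bar b_j/\bar\rho}\le M\exp\big(\varepsilon L(1+O(\varepsilon))/\bar\rho\big).$$
Thus $\bar b_j\le1+O(\varepsilon)$ for every $j$. *Accept* $\kappa$ and return the average flow. Floating-point weights with $O(\log n)$ bits suffice, because $L=n^{O(1)}$.

By Theorem 2(a), expanding the shortcuts gives a serving flow in $G$ with unscaled congestion at most $(1+O(\varepsilon))\kappa$.

**The search.** Sufficiently small guesses must be rejected. By Theorem 2(b), all guesses of at least $(1+\varepsilon)\kappa^*$ are accepted. Binary search therefore finds a rejected guess $\kappa$ and an accepted guess of at most $(1+\varepsilon)\kappa$, using $O(\log n)$ tests.

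Since $\kappa<(1+\varepsilon)\kappa^*$, the accepted flow has congestion at most $(1+O(\varepsilon))\kappa^*$. If $c=0$, then (6) and Theorem 2(c) give lengths $y$ with
$$\alpha(y)/(u\cdot y)>\kappa\ge(1-O(\varepsilon))\kappa^*.$$

**Running time.** There are $n^{o(1)}\varepsilon^{-3}$ calls to Theorem 3. Since $W=\tilde O(n/\varepsilon)$, each takes time $n^{\omega+o(1)}\varepsilon^{-3}$. The total is $n^{\omega+o(1)}\varepsilon^{-6}$.

**Output.** The values $|f_i|$ are read from the explicit top-level attempts. The arc loads come from Section 3.4 and Theorem 2(d).

To sample a route of commodity $i$, choose one of its $n^{o(1)}\varepsilon^{-3}$ top-level attempts in proportion to its flow, and follow Lemma 5. This visits at most $h^{D-j}$ items of level $j$. For each item, choose a round and draw a successful rule backward through the stored matrices $F_{i,\sigma}$. Then expand the shortcuts among its steps, which have width less than $B^j$. This takes time $B^jn^{o(1)}\varepsilon^{-2}$ per item. Summing over levels gives $n^{1+o(1)}\varepsilon^{-3}$. Cycles may be erased from the sampled walk, which only lowers loads and cost. ∎

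**Remark.** The primal guarantee also holds for undirected graphs. Replace each edge by two opposite arcs, and give them one shared weight in the test above. Rerouting never increases the load on an original arc, so Theorem 2(b) still holds. The loss in Theorem 2(a) doubles.

## 6. The exponent is conditionally optimal

The following is the standard reduction from triangle detection to reachability.

**Proposition 10.** *Suppose directed maximum multicommodity flow with unit capacities can be approximated within some finite factor in time $t(n)$. Then triangles in $n$-vertex graphs can be detected in time $t(3n)+O(n^2)$.*

*Proof.* Make three copies $v_1,v_2,v_3$ of each vertex $v$. For every ordered pair $(v,x)$ of adjacent vertices, add the arcs $(v_1,x_2)$ and $(v_2,x_3)$, and the commodity $(v_1,x_3)$. This commodity has a path exactly when the edge $vx$ lies in a triangle. So the optimum is positive exactly when a triangle exists. ∎

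Triangle detection is conjectured to require time $n^{\omega-o(1)}$; see [AV14]. Under this conjecture, Theorem 1 determines the exponent of approximate maximum multicommodity flow in terms of $n$.

The reduction also explains the use of matrix multiplication. By [VW18], a truly subcubic combinatorial approximation scheme would give a truly subcubic combinatorial algorithm for Boolean matrix multiplication.
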